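\documentclass{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Setup}[equation]{Setup}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\renewcommand{\O}{\mathcal O}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\et}{\mathrm{\acute{e}t}}
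\newcommand{\ov}{\overline}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}
\title[Fundamental groups of rigid spaces in characteristic $p$]{Finiteness theorems for fundamental groups of rigid spaces in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G22, 14F35, 14F20}
\maketitle

\begin{abstract}
Let $X$ be a proper rigid space with projective reduction over an algebraically closed non-archimedean field of characteristic $p$. We prove that $X$ has only finitely many finite \'etale covers of each degree, and that the maximal prosolvable quotient of $\pi_1(X)$ is topologically finitely generated. No restriction is placed on wild ramification. The second result follows from a uniform finiteness theorem: the dimension of $H^1$ of an $\F_\ell$-local system is at most a constant times its rank, with one constant for all primes $\ell$, including $\ell=p$.
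\end{abstract}

\section{Introduction}
Let $K$ be an algebraically closed non-archimedean field of characteristic $p>0$ and let $X$ be a connected proper rigid space over $K$. Heuer's Primitive Comparison Theorem implies that $H^n_\et(X,\LL)$ is finite for every $\F_p$-local system $\LL$ \cite[Corollary~3.4]{Heu}, as Scholze had shown in characteristic $0$ \cite{Sch}. There is a non-abelian question behind these results: is the \'etale fundamental group $\pi_1(X)$ topologically finitely generated?

For proper schemes, Lang and Serre proved that there are finitely many covers of each degree \cite{LS}, and Grothendieck proved finite generation \cite[X, Th\'eor\`eme~2.9]{SGA1}. Both arguments cut the variety down to a curve, but a non-algebraic rigid space need not contain any proper curve. Achinger, H\"ubner, Lara and Stix \cite{AHLS} record the question over $\mathbb C_p$, crediting Zavyalov, and prove in every characteristic that the \emph{tame} fundamental group is finitely generated. What remains are the covers that are wildly ramified along the special fibre of a formal model. In characteristic $p$, the degree of a cover does not even give a local bound for this ramification.

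\subsection{Finiteness of the fundamental group}
Following Li \cite{Li}, we say that $X$ has \emph{projective reduction} if it has a formal model with projective special fibre. This is a rigid analogue of the K\"ahler condition. It holds for example for the generic fibre of any formal deformation of a projective variety, algebraisable or not. Our main result treats wild covers of such spaces.

\begin{Theorem}\label{t:main}
Let $X$ be a connected proper rigid space over $K$ with projective reduction.
\begin{enumerate}
\item For each $n$, there are only finitely many finite \'etale covers of $X$ of degree $n$.
\item The maximal prosolvable quotient of $\pi_1(X)$ is topologically finitely generated. More generally, a quotient of $\pi_1(X)$ is topologically finitely generated as soon as it is so modulo some closed normal prosolvable subgroup.
\end{enumerate}
\end{Theorem}

Part 1 extends the finiteness of $H^1$ to all finite groups of coefficients. Part 2 applies in particular to the quotient that classifies solvable covers of tame covers (Corollary~\ref{c:tame}).

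\subsection{A uniform finiteness theorem}
Finiteness of each cohomology group is not enough for part~2. One needs a bound that is linear in the rank and independent of the prime.

\begin{Theorem}\label{t:uniform}
Let $X$ be as in Theorem~\ref{t:main}. There is a constant $c$ such that for every prime $\ell$ and every $\F_\ell$-local system $\LL$ on $X$,
\[\dim_{\F_\ell}H^1_\et(X,\LL)\leq c\cdot \rk\LL .\]
\end{Theorem}

Both theorems hold more generally if $X$ receives a surjection from a proper rigid space with projective reduction (Lemma~\ref{l:descent}).

We do not prove that $\pi_1(X)$ itself is finitely generated. Theorem~\ref{t:uniform} controls all abelian chief factors of $\pi_1(X)$. For the non-abelian ones, Theorem~\ref{t:main}.1 shows that each has finite multiplicity, but gives no uniform bound. We also make no claim about $p$-adic base fields, or about spaces such as Hopf varieties.

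\subsection{Strategy}
The special fibre of $X$ is finite over $\PP^d$. This map need not lift to $X$, and preimages of lines need not lift to proper curves. We nevertheless use lines, in three ways.

In \S\ref{s:lattices} we attach to an $\F_p$-local system a sheaf on $\PP^d$, and determine its sections on a general line. This bounds its slopes, whatever the ramification. That reducedness bounds slopes is also the principle behind the branchvarieties of Alexeev--Knutson \cite{AK}. Langer's boundedness theorem \cite{Lan} then leads to Theorem~\ref{t:main}.1 in \S\ref{s:small}. Li \cite{Li} used semistable sheaves on the special fibre in a related way to study Picard varieties.

The main step is the case $\ell=p$ of Theorem~\ref{t:uniform}, in \S\ref{s:p}. We prove a semicontinuity theorem for sections on a line, although the line has no deformation to the generic fibre. The proof is a variational form of Langton's elementary modifications \cite{Lgt}.

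For $\ell\neq p$, in \S\ref{s:l}, we lift a generic line with one point removed. We show that all Swan conductors at the ends of the resulting affinoid curve are $\leq 0$, and apply Huber's Euler characteristic formula \cite{Hub}. To compute the conductors we use Dwork's generic discs, and the description of ramification by connected components of preimages of discs, as in \cite{AS}, \cite{Ram} and \cite{Tem17}.

\section{Setup, notation, recollections}
\subsection{Rigid spaces and formal models}
Let $\O_K$ be the valuation ring of $K$, let $k$ be its residue field, and put $v=-\log|\cdot|$. Rigid spaces are taken over $\Spa(K,\O_K)$. A \emph{cover} is a finite \'etale cover, and local systems have finite rank. We identify local systems with representations of $\pi_1(X)$, so that $H^1_\et(X,\LL)=H^1(\pi_1(X),\LL)$.

Formal models are flat over $\O_K$. For coherent sheaves on them, and the finiteness of their proper direct images, we refer to \cite{Bos} and \cite{FK}. Let $\fX$ be a model of $X$ and let $Y\to X$ be finite with $Y$ reduced. As $K$ is algebraically closed, the power-bounded functions on $Y$ define a model $\fY$ that is finite over $\fX$ and has reduced special fibre $Y_k$ \cite[\S6.4]{BGR}. We call it the \emph{reduced model}. Thus projective reduction passes to normalisations and to covers.

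\subsection{Two reduction steps}
The following is a standard descent argument, cf.\ \cite[IX, \S5]{SGA1}.

\begin{Lemma}\label{l:descent}
Let $X'\to X$ be a surjective morphism of proper rigid spaces with $X$ connected. If the conclusions of Theorem~\ref{t:main}.1 and Theorem~\ref{t:uniform} hold for the connected components $X'_j$ of $X'$, then they hold for $X$.
\end{Lemma}
\begin{proof}
Choose base points on the $X'_j$ and paths from their images to a base point of $X$. Choose a $K$-point in each of the finitely many components of $X''=X'\times_XX'$. Joining its two projections to the base points in $X'$ gives an element of $\pi_1(X)$. Let $\Gamma$ be the closed subgroup generated by these elements and the images of the $\pi_1(X_j')$.

Let $Y\to X$ be a cover. A $\Gamma$-stable subset of its fibre defines an open and closed subset of $Y\times_XX'$ whose two pullbacks to $Y\times_XX''$ agree. The images in $Y$ of this subset and its complement are therefore disjoint. They cover $Y$, and are closed analytic by the Proper Mapping Theorem \cite{Kie}. So the given subset is $\pi_1(X)$-stable, and it follows that $\Gamma=\pi_1(X)$.

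Hence a homomorphism or a crossed homomorphism on $\pi_1(X)$ is determined by its restrictions to the $\pi_1(X'_j)$ and its values on a fixed finite set. This gives both claims.
\end{proof}

We may thus assume that $X$ is normal. Next, connectedness and normality are preserved under complete extensions $K'$ of $K$ \cite[\S3]{Con}. So $\pi_1(X_{K'})\to\pi_1(X)$ is surjective, and we may enlarge $K$. Dimension $0$ being trivial, we work in \S\S\ref{s:lattices}--\ref{s:l} in the following situation.

\begin{Setup}\label{setup}
The field $K$ is algebraically closed and spherically complete, with $|K^\times|=\R_{>0}$. The space $X$ is proper, normal and connected, of dimension $d\geq1$. It has a model $\fX$ whose special fibre $X_k$ is reduced and projective, of pure dimension $d$. By general projection we fix a finite morphism
\[q:X_k\to\PP^d=\PP^d_k\]
that is \'etale at the generic points $\eta_i$ of $X_k$. Let $e_i$ be its degree at $\eta_i$, and put $e=\sum e_i$ and $A=q^*\O(1)$.
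\end{Setup}

\subsection{Lattices and sheaves on $\PP^d$}
A \emph{lattice} in a coherent sheaf $E$ on $X$ is an $\O_K$-flat coherent sheaf on $\fX$ with generic fibre $E$. For any coherent sheaf $\cF$ on $\fX$ we write
\[\cF_k=\cF\otimes_{\O_K}k,\qquad \ov\cF=q_*\cF_k .\]
For a coherent sheaf $V$ on $\PP^d$ we put
\[\tau(V)=\deg V+\rk V .\]
This is the Euler characteristic of $V$ on a general line. It is additive and is determined by the Hilbert polynomial. Torsion sheaves and globally generated sheaves have degree $\geq0$. We write $\mu_{\max}$ for the maximal slope of a non-zero subsheaf.

The \emph{length} of $\bigoplus\O_K/a_j$ is $\sum v(a_j)$. It is additive on finitely presented torsion modules. The local ring of $\fX$ at $\eta_i$ is a valuation ring with value group $|K^\times|$ and residue field $k(\eta_i)$, and we use the same notion of length over it.

\section{The reduction of a local system}\label{s:lattices}
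This section proves the following statement. Its point is that none of the bounds involves the ramification of $\LL$. Let $P$ be the Hilbert polynomial of $\ov\O_\fX$.

\begin{Proposition}\label{p:lattice}
Let $\LL$ be an $\F_p$-local system of rank $r$ on $X$. Every lattice in $\LL\otimes\O_X$ has reduction with Hilbert polynomial $rP$. Moreover, there is a lattice $\cL$ such that:
\begin{enumerate}
\item $\ov\cL$ is torsion-free and $\mu_{\max}(\ov\cL)\leq0$;
\item every subsheaf $M\subseteq\ov\cL$ satisfies $\tau(M)\leq\dim H^0(X,\LL)$.
\end{enumerate}
\end{Proposition}

\subsection{Hilbert polynomials}
\begin{Lemma}\label{l:hilbert}
Let $E$ be a coherent sheaf on $X$ and $\cE$ a lattice in $E$. The Hilbert polynomial $P_E$ of $\ov\cE$ depends only on $E$. If $E$ is a vector bundle of rank $r$ that becomes trivial on a Galois cover of $X$, then $P_E=rP$.
\end{Lemma}
\begin{proof}
Choose a pseudo-uniformiser $\varpi$ such that $A$ lifts to a line bundle $\tilde A$ on $\fX/\varpi$. For a coherent sheaf $\cF$ on $\fX$, put
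\[P(\cF,m)=\frac1{v(\varpi)}\sum_i(-1)^i\Big(\len H^i(\cF/\varpi\otimes\tilde A^m)-\len H^i(\cF[\varpi]\otimes\tilde A^m)\Big).\]
This is additive in $\cF$ by the snake lemma. It vanishes if $\varpi\cF=0$, hence for all $\O_K$-torsion sheaves. So it depends only on the generic fibre of $\cF$. If $\cF$ is flat, then $R\Gamma(\cF/\varpi\otimes\tilde A^m)$ is a perfect complex over $\O_K/\varpi$, and therefore $P(\cF,m)=\chi(\cF_k\otimes A^m)$. This proves the first claim. The same definition works on an admissible blow-up $\fX'\to\fX$, using the pullback of $\tilde A$. By the Leray spectral sequence it gives the same function $P_E$, because higher direct images are torsion.

Now let $f:Y\to X$ be a cover of degree $n$ that trivialises $E$, and put $B=f_*\O_Y$. Then $E\otimes B\cong B^{\oplus r}$. By flattening \cite[Theorem~4.1]{BL}, we can choose $\fX'$ so that $E$ and $B$ have locally free lattices $\cE$ and $\mathcal B$ on it. Multiplication by $[\mathcal B_k]-n$ lowers the dimension filtration on $G_0(X'_k)$, so it is nilpotent. For fixed $m$, the function
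\[j\mapsto n^{-j}\big(P_{E\otimes B^{\otimes j}}(m)-rP_{B^{\otimes j}}(m)\big)\qquad(j\geq0)\]
is therefore a polynomial in $j$. It vanishes for $j\geq1$, hence also for $j=0$.
\end{proof}

\subsection{Restriction to lines}
Let $Y\to X$ be a connected cover with reduced model $\fY$, and let $\cA$ be the direct image of $\O_\fY$ on $\fX$. Since $Y_k$ is reduced of pure dimension $d$, the sheaf $\ov\cA$ is torsion-free.

\begin{Lemma}\label{l:codim1}
Any two irreducible components of $Y_k$ are joined by a chain of components in which consecutive members meet in dimension $d-1$.
\end{Lemma}
\begin{proof}
We must show that $Y_k$ stays connected after removing the preimage of a closed subset $T\subseteq\PP^d$ of codimension $\geq2$. An idempotent on the complement lifts uniquely to the corresponding open subset of $\fY$.

Over a standard chart $\A^d\subseteq\PP^d$, the generic fibre of $\fY$ is an affinoid $\Spa(B)$. Lifting the coordinates makes $B$ finite and torsion-free over $T_d=K\langle x_1,\dots,x_d\rangle$. As $B$ is normal, it is a reflexive $T_d$-module, hence the kernel of a map of finite free modules. Functions on the open subset $\A^d\setminus T$ of $\Spf\O_K\langle x_1,\dots,x_d\rangle$ extend uniquely to the whole formal scheme: this holds modulo each pseudo-uniformiser, by flat base change from a coefficient field $k\subseteq\O_K$. So our idempotent extends uniquely to $B$. These extensions glue to an idempotent on $Y$, which must be $0$ or $1$.
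\end{proof}

\begin{Lemma}\label{l:line}
For a general line $\lambda\subseteq\PP^d$, we have $H^0(\lambda,\ov\cA|_\lambda)=k$.
\end{Lemma}
\begin{proof}
For $d=1$, this says that $Y_k$ is reduced and connected. Let $d\geq2$. By semicontinuity it suffices to treat the generic line $x_j=\alpha_j+\beta_jx_1$, $2\leq j\leq d$, over $k'=k(\alpha,\beta)$. Its preimage $W$ in $Y_k$ is the generic fibre, over the Grassmannian, of a $\PP^{d-1}$-bundle over $Y_k$. So $W$ is reduced, and its components have function fields $F(\beta)$, where $F$ runs through the function fields of the components of $Y_k$. By Lemma~\ref{l:codim1}, $W$ is connected, since the generic line meets every hypersurface.

It remains to see that $k'$ is algebraically closed in $F(\beta)$. It is separably closed there by Bertini's irreducibility theorem \cite[Th\'eor\`eme~6.10]{Jou}. Suppose that $g\in F(\beta)$ and $g^p=\Psi(\alpha,\beta)\in k'$. We have $\alpha_j=x_j-\beta_jx_1$, so the $F$-linear derivation $\partial/\partial\beta_j$ gives
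\[0=-x_1\,\partial_{\alpha_j}\Psi+\partial_{\beta_j}\Psi .\]
As $x_1\notin k'$, all partial derivatives of $\Psi$ vanish. Hence $\Psi\in k'^p$ and $g\in k'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:lattice}]
The first assertion is Lemma~\ref{l:hilbert}. Choose a connected Galois cover $Y$ with group $G$ that trivialises $\LL$, and let $L$ be the corresponding $\F_p[G]$-module. Put
\[\cL=(L\otimes_{\F_p}\cA)^G .\]
This is a lattice in $\LL\otimes\O_X$. The quotient $(L\otimes\cA)/\cL$ embeds into $\bigoplus_{g\in G}L\otimes\cA$, so it is flat. Therefore $\ov\cL\subseteq(L\otimes\ov\cA)^G$, and in particular $\ov\cL$ is torsion-free.

Let $M\subseteq\ov\cL$. On a general line $\lambda$, the map $M|_\lambda\to L\otimes\ov\cA|_\lambda$ is still injective. By Lemma~\ref{l:line},
\[H^0(\lambda,M|_\lambda)\subseteq(L\otimes k)^G=L^G\otimes k .\]
This gives part 2, as $\tau(M)\leq h^0(\lambda,M|_\lambda)$. It also shows that a non-zero section of $M|_\lambda$ vanishes nowhere. So $M|_\lambda$ has no summand of positive degree, and $\deg M\leq0$.
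\end{proof}

\section{Finiteness of covers of given degree}\label{s:small}
The symmetric group $S_n$ embeds into $\mathrm{GL}_n(\F_p)$, so Theorem~\ref{t:main}.1 is a consequence of the following.

\begin{Theorem}\label{t:small}
For each $r$, there are only finitely many isomorphism classes of $\F_p$-local systems of rank $r$ on $X$.
\end{Theorem}

We first put the associated vector bundles into one family, and then use the rigidity of local systems.

\begin{Proposition}\label{p:bounded}
There are an affinoid $S$ and a coherent sheaf $E$ on $X\times S$ such that, for every $\F_p$-local system $\LL$ of rank $r$, the bundle $\LL\otimes\O_X$ is isomorphic to a fibre $E_s$ with $s\in S(K)$.
\end{Proposition}
\begin{proof}
By \cite[\S4]{Lan}, the torsion-free sheaves on $\PP^d$ with given Hilbert polynomial and $\mu_{\max}\leq0$ form a bounded family. This applies to the sheaves $\ov\cL$ of Proposition~\ref{p:lattice}. So there are $m$ and $N$ such that every $\cL_k$ is a quotient of $(A^{-m})^{\oplus N}$. All $\cL_k$ thus occur in one Quot scheme of $X_k$.

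Fix a pseudo-uniformiser $\varpi$. Let $\mathcal C_n$ be the stack of flat families of finitely presented sheaves on $\fX/\varpi^n$ over $\O_K/\varpi^n$. It is algebraic and locally of finite presentation \cite[Tag 08WC]{Sta}, and $\mathcal C_n\subseteq\mathcal C_{n+1}$ is a first order thickening. By the previous paragraph there is a smooth morphism $W_1\to\mathcal C_1$, with $W_1$ affine, whose image contains all the $\cL_k$. A smooth morphism from an affine scheme to an algebraic stack lifts along first order thickenings \cite[Tag 0CKI]{Sta}. So we get compatible smooth morphisms $W_n\to\mathcal C_n$ with $W_n$ affine. The ring $B=\varprojlim\O(W_n)$ is topologically of finite presentation over $\O_K$, and the universal sheaves define a coherent sheaf on $\fX\times\Spf B$. Let $S$ and $E$ be the generic fibres of $\Spf B$ and of this sheaf.

A lattice $\cL$ defines compatible points of $\mathcal C_n(\O_K/\varpi^n)$. Its reduction lifts to $W_1(k)$. By smoothness this point lifts successively to $W_n(\O_K/\varpi^n)$ for all $n$, compatibly with $\cL$. The resulting point $s\in S(K)$ has $E_s\cong\LL\otimes\O_X$.
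\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:small}]
A connected cover of $X$ has only constant global functions. Hence $\Hom(\LL\otimes\O_X,\LL'\otimes\O_X)=\Hom(\LL,\LL')\otimes K$. By the Noether--Deuring theorem, $\LL\otimes\O_X$ therefore determines $\LL$ up to isomorphism.

Let $S$ and $E$ be as in Proposition~\ref{p:bounded}. Let $\Sigma\subseteq S(K)$ be the set of points whose fibre is of the form $\LL\otimes\O_X$ with $\rk\LL=r$. We show by Noetherian induction on $S$ that these fibres fall into finitely many isomorphism classes. We may assume that $S$ is integral and $\Sigma$ is Zariski dense. It then suffices to find a non-empty Zariski open subset of $S$ over which all fibres are isomorphic.

The fibre dimension of $E$ is $r$ on $X\times\Sigma$, hence $\geq r$ everywhere. The locus where it is $>r$ has closed image in $S$, and this image misses $\Sigma$. So $E$ is locally free of rank $r$ on $X\times U$, for a smooth dense Zariski open $U\subseteq S$. Let $F$ denote absolute Frobenius, and let $H=\mathcal{H}om(F^*E,E)$. The cohomology groups of $H$ are finite $\O(S)$-modules \cite{Kie}, hence generically free. After shrinking $U$, the map
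\[H^0(X\times S,H)\to\Hom(F^*E_s,E_s)\]
is therefore surjective for all $s\in U(K)$.

Choose $s\in\Sigma\cap U$ and write $E_s=\LL\otimes\O_X$. The canonical isomorphism $F^*E_s\cong E_s$ extends to a map $\phi:F^*E\to E$. By properness, $\phi$ is an isomorphism on $X\times U$ after shrinking $U$ around $s$. By \cite[Proposition~4.1.1]{Kat}, its fixed points form an $\F_p$-local system $\mathbb M$ on $X\times U$, with $\mathbb M\otimes\O=E$ and $\mathbb M_s=\LL$.

By proper base change in degree $0$ \cite[Theorem~1.4]{Heu}, the identity of $\LL$ extends to a map $\mathrm{pr}_X^*\LL\to\mathbb M$ over $X\times V$, for some affinoid neighbourhood $V$ of $s$. This gives a section of $H'=\mathcal{H}om(\mathrm{pr}_X^*E_s,E)$ over $X\times V$ that is the identity at $s$. But
\[H^0(X\times V,H')=H^0(X\times S,H')\otimes_{\O(S)}\O(V)\]
by \cite{Kie}. So some section over $X\times S$ is the identity at $s$ as well. It is an isomorphism over a Zariski open neighbourhood of $s$, as required.
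\end{proof}

\section{Uniform finiteness for $p$-torsion coefficients}\label{s:p}
We now prove the case $\ell=p$ of Theorem~\ref{t:uniform}, with an explicit constant. Choose $m\geq1$ and a surjection $\O(-m)^{\oplus N}\to\ov\O_\fX$, and put
\[\theta=\frac1{8N(2m)^d},\qquad g=1-\tau(\ov\O_\fX).\]
So $g$ is the arithmetic genus of the preimage in $X_k$ of a general line.

\begin{Theorem}\label{t:p}
Every $\F_p$-local system $\LL$ on $X$ satisfies $\dim H^1_\et(X,\LL)\leq 2eg\theta^{-1}\rk\LL$.
\end{Theorem}

The key is a semicontinuity statement.

\begin{Proposition}\label{p:semicont}
For every lattice $\cQ$ in the trivial bundle $\O_X^h$, there is a subsheaf $M\subseteq\ov\cQ$ with $\tau(M)\geq\theta h/2e$.
\end{Proposition}

If $q$ lifted to $\fX$, one could take for $M$ the reduction of the saturation of $\O_{\PP^d}^h$ in the direct image of $\cQ$. In general this makes no sense. One can instead consider the subsheaf of $\ov\cQ$ generated by the reductions of the constant sections, but these may all lie in a subsheaf of rank one. We will enlarge $\cQ$ just enough to prevent this.

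\begin{proof}[Proof of Theorem~\ref{t:p}, assuming Proposition~\ref{p:semicont}]
Let $r=\rk\LL$. Any $h$ linearly independent classes in $H^1_\et(X,\LL)$ define an extension
\[0\to\LL\to\LL'\to\F_p^h\to0\]
with $H^0(X,\LL')=H^0(X,\LL)$. Let $\cL'$ be the lattice that Proposition~\ref{p:lattice} attaches to $\LL'$. Let $\cQ$ be its image in $\O_X^h$, and let $\cL$ be the kernel of $\cL'\to\cQ$. Then $\cL$ is a lattice in $\LL\otimes\O_X$, so $\tau(\ov\cL)=r(1-g)$. As $\cQ$ is flat, the sequence $0\to\ov\cL\to\ov{\cL'}\to\ov\cQ\to0$ is exact. Apply Proposition~\ref{p:lattice}.2 to the preimage in $\ov{\cL'}$ of the subsheaf $M$ from Proposition~\ref{p:semicont}. We get
\[r(1-g)+\theta h/2e\leq\dim H^0(X,\LL')\leq r.\qedhere\]
\end{proof}

\subsection{A bound for sections}
We need a bound that is linear in the rank.

\begin{Lemma}\label{l:grid}
Let $V$ be a torsion-free sheaf on $\PP^d$ with $\mu_{\max}(V)\leq m$. Then $h^0(V)\leq2(2m)^d\rk V$.
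\end{Lemma}
\begin{proof}
Let $W\subseteq H^0(V)$ be a subspace that generates a subsheaf $V_0$ of rank $\rho$. We show $\dim W\leq2(2m)^d\rho$ by induction on $\rho$. The case $\rho=0$ is clear.

Choose a grid $\Sigma=\Sigma_1\times\dots\times\Sigma_d\subseteq\A^d$ with $|\Sigma_j|=2m$, at whose points $V_0$ is locally free. Let $W_1\subseteq W$ be the space of sections that vanish on $\Sigma$ as sections of $V_0$. It has codimension at most $(2m)^d\rho$. Let $\rho_1$ be the rank of the subsheaf that $W_1$ generates.

Choose $\rho$ generically independent elements of $W$, of which $\rho_1$ lie in $W_1$. Their wedge product is a non-zero section of $\det V_0$, that is, a polynomial of degree at most $m\rho$. It has multiplicity $\geq\rho_1$ at each point of $\Sigma$. The Schwartz--Zippel lemma with multiplicities \cite[\S2]{DKSS} bounds the sum of these multiplicities by the degree times $(2m)^{d-1}$. So $\rho_1\leq\rho/2$, and by induction $\dim W\leq(2m)^d\rho+2(2m)^d\rho_1\leq2(2m)^d\rho$.
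\end{proof}

\subsection{Proof of Proposition~\ref{p:semicont}}
\emph{Step 1: choice of a constant lattice.} For an $\O_K$-lattice $\Lambda\subseteq K^h$, put
\[\cQ_\Lambda=\cQ+\Lambda\otimes\O_\fX,\qquad\cR_\Lambda=\cQ_\Lambda/\cQ .\]
For a coherent $\O_K$-torsion sheaf $\cR$ on $\fX$, let $\len\cR=\sum_ie_i\len\cR_{\eta_i}$. Let $\vol$ be the function on lattices in $K^h$ with $\vol(\O_K^h)=0$ and $\vol\Lambda'-\vol\Lambda=\len(\Lambda'/\Lambda)$ for $\Lambda\subseteq\Lambda'$. We consider
\[\Phi(\Lambda)=\theta\vol\Lambda-\len\cR_\Lambda .\]
This function is bounded above. Indeed, choose $\Lambda_0$ with $\cQ\subseteq\Lambda_0\otimes\O_\fX$. Then
\[\len\cR_\Lambda\geq e\cdot\len\big((\Lambda+\Lambda_0)/\Lambda_0\big)\geq\theta(\vol\Lambda-\vol\Lambda_0).\]

The function $\Phi$ is Lipschitz for the metric $\dist(\Lambda,\Lambda')=\len((\Lambda+\Lambda')/(\Lambda\cap\Lambda'))$. By our assumptions on $K$, every norm on $K^h$ comes from a lattice, so this metric is complete. Ekeland's variational principle \cite{Eke} therefore gives a lattice $\Lambda$ with
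\begin{equation}\label{eq:ekeland}
\Phi(\Lambda')\leq\Phi(\Lambda)+\tfrac\theta2\dist(\Lambda,\Lambda')\qquad\text{for all }\Lambda'.
\end{equation}
We fix this $\Lambda$ and write $\cR=\cR_\Lambda$ and $\Lambda_k=\Lambda\otimes k$. In the next two steps, $a\in\O_K$ has sufficiently small valuation $t>0$.

\emph{Step 2: the subsheaf $V_0\subseteq\ov{\cQ_\Lambda}$ generated by $\Lambda_k$ has rank at least $\theta h/2e$.} Let $\rho_i$ be the dimension of the span of $\Lambda_k$ in $\cQ_\Lambda\otimes k(\eta_i)$. It is the number of elementary divisors of $\Lambda\otimes\O_\fX\subseteq\cQ_\Lambda$ at $\eta_i$ that are units. Passing from $\Lambda$ to $a^{-1}\Lambda$ thus increases $\len\cR_\Lambda$ by $t\sum e_i\rho_i$. It increases the volume by $th$, which is also the distance moved. So \eqref{eq:ekeland} gives $\sum e_i\rho_i\geq\theta h/2$. Finally, $\sum e_i\rho_i$ is the rank of $\ov\O_\fX\cdot V_0$, which is at most $e\rk V_0$.

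\emph{Step 3: for every subspace $U\subseteq\Lambda_k$ of codimension $u$, we have}
\begin{equation}\label{eq:shrink}
\rk q_*(\cR_k/\O_{X_k}U)\leq2\theta u .
\end{equation}
Write $\Lambda=\Lambda_1\oplus\Lambda_2$ with $\Lambda_1\otimes k=U$, and put $\Lambda'=\Lambda_1\oplus a\Lambda_2$. The sheaf $\mathcal T=\cR/\O_\fX\Lambda_1$ is generated by $\Lambda_2$, so $\cR/\cR_{\Lambda'}=\mathcal T/a\mathcal T$. The length of this is $t\rk\ov{\mathcal T}$, and $\rk\ov{\mathcal T}$ is the left side of \eqref{eq:shrink}. The volume drops by $tu=\dist(\Lambda,\Lambda')$. So \eqref{eq:ekeland} gives $\rk\ov{\mathcal T}\leq\frac32\theta u$.

\emph{Step 4: every quotient of $\ov\cR$ has $\tau\geq0$.} Otherwise, removing torsion and taking the last Harder--Narasimhan quotient, we find a non-zero semistable torsion-free quotient $V$ of $\ov\cR$ of negative slope. The map $\Lambda_k\otimes\ov\O_\fX\to\ov\cR\to V$ defines a linear map
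\[\Lambda_k\to\Hom(\ov\O_\fX,V)\subseteq H^0(V(m))^{\oplus N}.\]
By Lemma~\ref{l:grid}, its kernel $U$ has codimension $u\leq2N(2m)^d\rk V$. The sheaf $V$ is a quotient of $q_*(\cR_k/\O_{X_k}U)$. By \eqref{eq:shrink} and the choice of $\theta$, we get $\rk V\leq2\theta u\leq\frac12\rk V$, a contradiction.

\emph{Step 5: conclusion.} Consider the exact sequence
\[0\to C\to\ov\cQ\to\ov{\cQ_\Lambda}\to\ov\cR\to0\]
that defines $C$. The two middle terms have the same Hilbert polynomial by Lemma~\ref{l:hilbert}, so $\tau(C)=\tau(\ov\cR)$. Let $M\subseteq\ov\cQ$ be the preimage of $V_0$, and let $C'$ be the cokernel of $V_0\to\ov\cR$. From the exact sequence
\[0\to C\to M\to V_0\to\ov\cR\to C'\to0\]
we get $\tau(M)=\tau(V_0)+\tau(C')$. Now $\tau(C')\geq0$ by Step 4, and $\tau(V_0)\geq\rk V_0$ because $V_0$ is globally generated. Step 2 finishes the proof.\qed

\section{Uniform finiteness for coefficients prime to $p$}\label{s:l}
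The remaining case of Theorem~\ref{t:uniform} is the following.

\begin{Theorem}\label{t:l}
There is a constant $c$ such that $\dim H^1_\et(X,\LL)\leq c\cdot\rk\LL$ for all primes $\ell\neq p$ and all $\F_\ell$-local systems $\LL$ on $X$.
\end{Theorem}

All field extensions in this section are complete and algebraically closed. A tuple of integral elements is \emph{generic} over a subfield $K_0$ if its residues are algebraically independent over the residue field of $K_0$. Evaluation at such a tuple computes the Gauss norm of polynomials over $K_0$. Neighbourhoods and compactness refer to Berkovich spaces.

\subsection{Generic lines and generic balls}
\begin{Lemma}\label{l:bertini}
Let $\Spa(B)\to\D^d$ be a finite surjection onto the closed unit polydisc over $K_0$, where $B$ is a normal domain. Assume that it is \'etale over the origin. Let $b=(1,b_2,\dots,b_d)$, where $(b_2,\dots,b_d)$ lies in an extension $K'$ and is generic over $K_0$. Let $B'$ be the pullback of $B$ along $t\mapsto tb$, modulo its $K'\langle t\rangle$-torsion. Then $\Spa(B')$ is connected.
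\end{Lemma}
\begin{proof}
Choose $f\in B$ that separates the points over the origin. Its characteristic polynomial $\Psi$ over $K_0\langle x_1,\dots,x_d\rangle$ is irreducible, and $\Psi=\prod_i(T-f_i)$ with $f_i\in K_0[[x_1,\dots,x_d]]$. If $B'$ were a non-trivial product, then for some non-empty proper subset $I$ of the indices, $\prod_{i\in I}(T-f_i(tb))$ would have coefficients in $K'\langle t\rangle$.

Let $\gamma=\sum\gamma_n$ be a coefficient of $\prod_{i\in I}(T-f_i)$, with $\gamma_n$ homogeneous of degree $n$. Then $\|\gamma_n\|=|\gamma_n(b)|\to0$, so $\gamma\in K_0\langle x_1,\dots,x_d\rangle$. This contradicts the irreducibility of $\Psi$.
\end{proof}

Let $x\in X(K')$ be a point whose reduction lies over $\eta_i$. Since $\fX$ is smooth at $\eta_i$, the residue class of $x$ in $X_{K'}$ is an open unit polydisc. For $0<s<1$, let $B(x,s)$ be the closed ball of radius $s$ around $x$. It does not depend on the coordinates. For a local system $\LL$ on $X$, the number
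\begin{equation}\label{eq:n}
n_i(s)=\dim H^0(B(x,s),\LL)
\end{equation}
does not depend on $x$. Indeed, only one Berkovich point of $X$ reduces to $\eta_i$, and $x$ is an embedding of its completed residue field into $K'$. Two such embeddings agree in a common extension, and $H^0$ is unchanged by extending the field.

\subsection{A test curve}
Choose an extension $K_1$ of $K$ with residue field $k_1$, and a hyperplane $H\subseteq\PP^d_{k_1}$ that is generic over $k$. Let $x_1,\dots,x_d$ be affine coordinates on its complement $\A^d$. Let $U\subseteq X_{K_1}$ be the affinoid subdomain of points that reduce into $q^{-1}(\A^d)$. Since $X$ is proper, $U$ is a Weierstrass domain in some affinoid neighbourhood $V$ \cite[Theorem~5.1]{Tem00}. We can thus lift the $x_j$ to functions $\tilde x_j$ on $U$ that extend to $V$. They define a finite map $\tilde x:U\to\D^d$ of degree $e$.

Choose $o=(o_1,\dots,o_d)$ in an extension $K_2$, generic over $K_1$. Then $\tilde x$ is \'etale over $o$. Choose $(\beta_2,\dots,\beta_d)$ in a further extension $K_3$, generic over $K_2$. The line through $o$ with direction $(1,\beta_2,\dots,\beta_d)$ is given by
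\[\tilde x_j=\alpha_j+\beta_j\tilde x_1\qquad(2\leq j\leq d),\]
where $(\alpha,\beta)$ is generic over $K_1$. Let $Z\subseteq U_{K_3}$ be the preimage of this line, with its isolated and embedded points removed. It is a reduced affinoid curve, of degree $e$ over the unit disc. We stress that $Z$ is chosen once and for all.

\begin{Lemma}\label{l:surj}
For every connected cover $Y\to X$, the curve $Y\times_XZ$ is connected. Hence $H^1_\et(X,\LL)\to H^1_\et(Z,\LL)$ is injective for every local system $\LL$.
\end{Lemma}
\begin{proof}
The hyperplane $H$ contains no hypersurface defined over $k$. By Lemma~\ref{l:codim1}, the preimage of $\A^d$ in $Y_k\otimes k_1$ is therefore connected. This is the reduction of $Y\times_XU$, so that affinoid is connected. Now apply Lemma~\ref{l:bertini} over $K_2$, with origin $o$.
\end{proof}

We next describe the ends of $Z$. The reduction of our line meets $H$ in a point $\infty$. This point is generic on $H$, so it lies over the generic point of $\PP^d_k$. It therefore has $e$ preimages under $q$. Let $\xi$ be one of them, lying over $\eta_i$ say.

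In the chart with coordinates $(1/x_1,x_2/x_1,\dots,x_d/x_1)$, choose an affine open over $k_1$ that meets $H$ and over which $q$ is \'etale. Let $V'\subseteq X_{K_1}$ be the corresponding affinoid, and lift the coordinates to functions $\hat z,\hat y_2,\dots,\hat y_d$ on $V'$. Put
\[z=1/\tilde x_1,\qquad y_j=\tilde x_j/\tilde x_1 .\]
On $V'\cap U=\{|\hat z|=1\}$ we have $|z-\hat z|<\gamma$ and $|y_j-\hat y_j|<\gamma$ for some $\gamma<1$. By compactness, there is $\rho_0\in(\gamma,1)$ such that $z$ and the $y_j$ are defined and satisfy these inequalities on $\{|\hat z|>\rho_0\}$.

The residue class of $\xi$ is the open polydisc $\{|\hat z|<1,\ |\hat y_j-\beta_j|<1\}$. Let $\Omega$ be the part of it where $|\hat z|>\rho_0$. Since $\gamma<\rho_0$, the Schwarz lemma shows that $(z,y)$ differs from $(\hat z,\hat y)$ by an isometric automorphism of $\Omega$. So the preimage of our line in $V$ meets $\Omega$ in the annulus
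\[C_\xi=\{\rho_0<|z|<1,\ y_j=\beta_j+\alpha_jz\}.\]
This annulus is attached to $Z$ at $|z|=1$. As $Z$ has degree $e$ over the disc, the $e$ annuli $C_\xi$ account for all boundary points of $Z$.

\begin{Lemma}\label{l:discs}
Let $\rho\in(\rho_0,1)$. Let $x$ be a point of $C_\xi$ over an extension of $K_3$ with $z(x)=au$, where $a\in K$ has $|a|=\rho$ and $u$ is generic over $K_3$. For $s<\rho$, the disc $D(x,s)=\{|z-z(x)|\leq s\}\subseteq C_\xi$ satisfies
\[\dim H^0(D(x,s),\LL)=n_i(s).\]
\end{Lemma}
\begin{proof}
The residue of $y_j(x)$ is that of $\beta_j$, so $(u,y(x),\alpha)$ is generic over $K_1$. Thus $\alpha$ is generic over the completed algebraic closure $K_0$ of $K_1(z(x),y(x))$. The point $x$, the ball $B(x,s)$ and its coordinates $(z,y)$ are all defined over $K_0$. In these coordinates, $D(x,s)$ is the line through the centre with direction $(1,\alpha_2,\dots,\alpha_d)$. By Lemma~\ref{l:bertini}, connected covers of $B(x,s)$ stay connected over $D(x,s)$. Now use \eqref{eq:n}.
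\end{proof}

\subsection{Swan conductors}
Let $\LL$ be an $\F_\ell$-local system of rank $r$ on $X$, with $\ell\neq p$. Choose a Galois cover that trivialises it. Let $L$ be the corresponding representation and $\chi_L$ its Brauer character.

After increasing $\rho_0$, the preimage of $C_\xi$ in this cover is a disjoint union of annuli. Choose one of them, let $n$ be the order of its stabiliser, and choose a coordinate $w$ on it with $|z|=|w|^n$. The elements $\sigma$ of the stabiliser with $|\sigma(w)/w-1|<1$ form a $p$-group $I$, the wild inertia group. For $1\neq\sigma\in I$ the function $\sigma(w)/w-1$ has no zeros, so
\[|\sigma(w)/w-1|=c_\sigma|w|^{m_\sigma}\]
with $c_\sigma>0$ and $m_\sigma\in\mathbb Z$. The Swan conductor of $\LL$ at this end is
\[\sw_\xi(\LL)=\frac1n\sum_{1\neq\sigma\in I}m_\sigma\,(r-\chi_L(\sigma)).\]
Huber's Grothendieck--Ogg--Shafarevich formula \cite[\S10]{Hub} says that
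\begin{equation}\label{eq:GOS}
\chi(Z,\LL)=r\,\chi(Z,\F_\ell)-\sum_\xi\sw_\xi(\LL).
\end{equation}
It is stated for smooth curves, but normalising $Z$ changes both sides by the same amount.

\begin{Lemma}\label{l:swan}
We have $\sw_\xi(\LL)\leq0$.
\end{Lemma}
\begin{proof}
For $\rho\in(\rho_0,1)$, put $\epsilon_\sigma=c_\sigma\rho^{m_\sigma/n}$ for $\sigma\neq1$, and $\epsilon_1=0$. The function
\[\delta(\rho)=-\sum_{1\neq\sigma\in I}(r-\chi_L(\sigma))\log\epsilon_\sigma\]
is affine in $\log\rho$, with slope $-\sw_\xi(\LL)$. It suffices to show that it is non-decreasing.

Take $x$ as in Lemma~\ref{l:discs}, and a point $x'$ above it in the chosen annulus. The open disc $\{|w/w(x')-1|<1\}$ is a Galois cover of $\{|z/z(x)-1|<1\}$ with group $I$. The function $\prod_{\sigma\in I}(\sigma(w)/w(x')-1)$ is a coordinate on the quotient that vanishes at $x$, so it has the same absolute value as $z/z(x)-1$. Hence for $t<1$, the closed disc $\{|w/w(x')-1|\leq t\}$ is a connected component of the preimage of $D(x,s)$, where
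\[s=\rho\prod_{\sigma\in I}\max(t,\epsilon_\sigma).\]
Its stabiliser is $I_t=\{\sigma:\epsilon_\sigma\leq t\}$. So $ds/s=|I_t|\,dt/t$, and $n_i(s)=\dim L^{I_t}$ by Lemma~\ref{l:discs}. As $I_t$ has order prime to $\ell$, we obtain
\[\int_0^\rho(r-n_i(s))\frac{ds}s=\int_0^1\sum_{\sigma\in I_t}(r-\chi_L(\sigma))\frac{dt}t=\delta(\rho).\]
The integrand on the left is non-negative and does not depend on $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:l}]
Since $Z$ is an affinoid curve, $H^2_\et(Z,\LL)=0$. By Lemma~\ref{l:surj}, formula \eqref{eq:GOS} and Lemma~\ref{l:swan},
\[\dim H^1_\et(X,\LL)\leq\dim H^1_\et(Z,\LL)\leq r-\chi(Z,\LL)\leq\big(1-\chi(Z,\F_\ell)\big)r .\]
By semistable reduction, $\chi(Z,\F_\ell)$ is finite and independent of $\ell$.
\end{proof}

Theorems~\ref{t:p} and~\ref{t:l} together prove Theorem~\ref{t:uniform}.

\section{Finite generation}
We return to an arbitrary $X$ as in Theorem~\ref{t:main}, and let $c$ be the constant of Theorem~\ref{t:uniform}. The passage from cohomology to generators is a counting argument of Gasch\"utz \cite{Gas}. The following is a quantitative form of Theorem~\ref{t:main}.2.

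\begin{Theorem}\label{t:generation}
Let $\Gamma$ be a quotient of $\pi_1(X)$, let $R\subseteq\Gamma$ be a closed normal prosolvable subgroup, and let $n>c+1$. If $\Gamma/R$ is topologically generated by $n$ elements, then so is $\Gamma$.
\end{Theorem}
\begin{proof}
By compactness we may assume that $\Gamma$ is finite. We use induction on $|R|$. If $R\neq1$, it contains a minimal normal subgroup $M$ of $\Gamma$, which is an $\F_\ell$-vector space for some $\ell$. By induction, $\Gamma/M$ has a generating $n$-tuple. This tuple has $|M|^n$ lifts to $\Gamma$.

A lift that does not generate $\Gamma$ generates a complement of $M$, by minimality of $M$. Each complement contains exactly one lift. Since $H^1(\Gamma/M,M)$ injects into $H^1(\pi_1(X),M)$, the number of complements is at most
\[|Z^1(\Gamma/M,M)|\leq|M|\cdot|H^1(\Gamma/M,M)|\leq|M|^{1+c}<|M|^n .\]
So some lift generates $\Gamma$.
\end{proof}

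\begin{Corollary}\label{c:tame}
Let $N$ be the kernel of the map from $\pi_1(X)$ to the tame fundamental group $\pi_1^{\mathrm t}(X/K)$, and let $N/N'$ be the maximal prosolvable quotient of $N$. Then $\pi_1(X)/N'$ is topologically finitely generated.
\end{Corollary}
\begin{proof}
The group $\pi_1^{\mathrm t}(X/K)$ is topologically finitely generated by \cite{AHLS}. Apply Theorem~\ref{t:generation}.
\end{proof}

\begin{Remark}
Projective reduction passes to covers, so our results apply to all open subgroups of $\pi_1(X)$. By Theorem~\ref{t:generation}, the group $\pi_1(X)$ is finitely generated if and only if its quotient by the maximal normal prosolvable subgroup is. This remaining question cannot be settled by bounds on $H^1$ alone: there are profinite groups that satisfy such a bound and are not finitely generated \cite[Example~2.6]{Dam}.
\end{Remark}

\begin{thebibliography}{AHLS26}
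\bibitem[AHLS26]{AHLS} P.~Achinger, K.~H\"ubner, M.~Lara, J.~Stix. Tame fundamental groups of rigid spaces. \emph{Preprint, arXiv:2608.12601}, 2026.
\bibitem[AK10]{AK} V.~Alexeev, A.~Knutson. Complete moduli spaces of branchvarieties. \emph{J. Reine Angew. Math.}, 639, 2010.
\bibitem[AS02]{AS} A.~Abbes, T.~Saito. Ramification of local fields with imperfect residue fields. \emph{Amer. J. Math.}, 124, 2002.
\bibitem[BGR84]{BGR} S.~Bosch, U.~G\"untzer, R.~Remmert. \emph{Non-Archimedean analysis}. Springer, 1984.
\bibitem[BL93]{BL} S.~Bosch, W.~L\"utkebohmert. Formal and rigid geometry II. Flattening techniques. \emph{Math. Ann.}, 296, 1993.
\bibitem[Bos14]{Bos} S.~Bosch. \emph{Lectures on formal and rigid geometry}. Lecture Notes in Math. 2105. Springer, 2014.
\bibitem[Con99]{Con} B.~Conrad. Irreducible components of rigid spaces. \emph{Ann. Inst. Fourier}, 49, 1999.
\bibitem[Dam11]{Dam} E.~Damian. The generation of the augmentation ideal in profinite groups. \emph{Israel J. Math.}, 186, 2011.
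\bibitem[DKSS13]{DKSS} Z.~Dvir, S.~Kopparty, S.~Saraf, M.~Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. \emph{SIAM J. Comput.}, 42, 2013.
\bibitem[Eke74]{Eke} I.~Ekeland. On the variational principle. \emph{J. Math. Anal. Appl.}, 47, 1974.
\bibitem[FK18]{FK} K.~Fujiwara, F.~Kato. \emph{Foundations of rigid geometry I}. European Mathematical Society, 2018.
\bibitem[Gas59]{Gas} W.~Gasch\"utz. Die Eulersche Funktion endlicher aufl\"osbarer Gruppen. \emph{Illinois J. Math.}, 3, 1959.
\bibitem[Heu24]{Heu} B.~Heuer. The Primitive Comparison Theorem in characteristic $p$. \emph{Preprint, arXiv}, 2024.
\bibitem[Hub01]{Hub} R.~Huber. Swan representations associated with rigid analytic curves. \emph{J. Reine Angew. Math.}, 537, 2001.
\bibitem[Jou83]{Jou} J.-P.~Jouanolou. \emph{Th\'eor\`emes de Bertini et applications}. Birkh\"auser, 1983.
\bibitem[Kat73]{Kat} N.~M.~Katz. $p$-adic properties of modular schemes and modular forms. In \emph{Modular functions of one variable III}, Lecture Notes in Math. 350. Springer, 1973.
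\bibitem[Kie67]{Kie} R.~Kiehl. Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie. \emph{Invent. Math.}, 2, 1967.
\bibitem[Lan75]{Lgt} S.~G.~Langton. Valuative criteria for families of vector bundles on algebraic varieties. \emph{Ann. of Math.}, 101, 1975.
\bibitem[Lan04]{Lan} A.~Langer. Semistable sheaves in positive characteristic. \emph{Ann. of Math.}, 159, 2004.
\bibitem[Li20]{Li} S.~Li. On rigid varieties with projective reduction. \emph{J. Algebraic Geom.}, 29, 2020.
\bibitem[LS57]{LS} S.~Lang, J.-P.~Serre. Sur les rev\^etements non ramifi\'es des vari\'et\'es alg\'ebriques. \emph{Amer. J. Math.}, 79, 1957.
\bibitem[Ram05]{Ram} L.~Ramero. Local monodromy in non-archimedean analytic geometry. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 102, 2005.
\bibitem[Sch13]{Sch} P.~Scholze. $p$-adic Hodge theory for rigid-analytic varieties. \emph{Forum Math. Pi}, 1, 2013.
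\bibitem[SGA1]{SGA1} A.~Grothendieck. \emph{Rev\^etements \'etales et groupe fondamental}. Lecture Notes in Math. 224. Springer, 1971.
\bibitem[Sta]{Sta} The Stacks Project Authors. \emph{The Stacks project}.
\bibitem[Tem00]{Tem00} M.~Temkin. On local properties of non-Archimedean analytic spaces. \emph{Math. Ann.}, 318, 2000.
\bibitem[Tem17]{Tem17} M.~Temkin. Metric uniformization of morphisms of Berkovich curves. \emph{Adv. Math.}, 317, 2017.
\end{thebibliography}
\end{document}
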